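\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\esssup}{ess\,sup}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Periodic patterns in neural fields on unbounded domains]{On the Stability of Periodic Patterns in Neural Field Models on Unbounded Domains}
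\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{neural field, infinite delay, linearised stability, Hopf bifurcation, hexagonal pattern, Carleson measure}

\begin{abstract}
On an unbounded domain, a neural field with finite propagation speed has infinite delay and its periodic patterns have no spectral gap. We prove a principle of linearised stability for this situation, in every space dimension. A spectrally stable periodic pattern whose neutral modes diffuse with a common group velocity is stable against all perturbations that are small in the supremum norm. No decay or periodicity of the perturbation is assumed. The perturbed solution approaches a slowly modulated copy of the pattern at the rate $t^{-1/2}$. The theorem also covers the Swift--Hohenberg equation and reaction-diffusion systems, where stability against bounded perturbations was known for wave trains on the line. As applications, we determine the stability on $\RR^n$ of the oscillations and waves created in a Hopf bifurcation, and we prove the stability in the whole plane of hexagons created in a Turing bifurcation.
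\end{abstract}

\maketitle

\section{Introduction}
Neural field models describe the mean activity of cortical tissue by integro-differential equations \cite{WC,Amari}. Since signals travel at a finite speed, these equations contain delays that grow with distance. On a bounded domain their local bifurcation theory is well developed. Van Gils, Janssens, Kuznetsov and Visser \cite{GJKV} and Veltz and Faugeras \cite{VF} reduce the dynamics to a finite dimensional center manifold, where normal form coefficients decide whether a bifurcating solution is stable. The authors of \cite{GJKV} close by singling out unbounded domains, with their infinite delays, as a mathematical challenge. Much of the modelling literature is set on such domains, from the hallucination patterns of Ermentrout and Cowan \cite{EC} to oscillations and waves induced by delay \cite{AH,VCM}. There the stability of a pattern is usually tested against periodic perturbations only, or inferred from formal amplitude equations.

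We consider $p\ge1$ populations on $\RR^n$, with potentials governed by
\begin{equation}\tag{NF}\label{NF}
\left\{
\begin{aligned}
\frac{\partial V_i}{\partial t}(t,x)&=-\alpha_iV_i(t,x)+\sum_{j=1}^p\int_{\RR^n}J_{ij}(y)S_j\bigl(V_j(t-\tau_{ij}(y),x-y)\bigr)\,dy&&t\ge0\\
V(t,x)&=\phi(t,x)&&t\le0
\end{aligned}
\right.
\end{equation}
where $\alpha_i>0$ and the history $\phi$ is bounded and continuous. A typical delay is $\tau_0+|y|/v$, with $v$ the propagation speed. Our question is whether a spectrally stable solution that is periodic in space and time survives an arbitrary small change of its history.

The difficulty is that a bounded perturbation can displace the pattern by different amounts in regions that are far apart. To leading order the local displacement $\psi$ obeys a parabolic system whose nonlinearity is quadratic in $\nabla\psi$. For bounded data $\nabla\psi$ decays like $t^{-1/2}$, whatever the dimension. The nonlinearity is therefore of order $1/t$, which is not integrable.

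The same difficulty is familiar for partial differential equations. Stability against localised perturbations goes back to Schneider \cite{S96,S98}, see \cite{Uecker} for rolls in the plane. Displacements with a localised gradient are treated in \cite{SSSU,JNRZ} on the line and by Melinand and Rodrigues \cite{MR} for doubly periodic patterns in the plane. For perturbations that are merely bounded, the closest results are those of Hilder, de Rijk and Schneider \cite{HRS} for the real Ginzburg--Landau equation and of de Rijk \cite{dR} for reaction-diffusion wave trains on the line. In \cite{dR} the critical term is removed by a Cole--Hopf transformation. In general no such transformation exists when the displacement has several components, as for hexagons, or when its equation is anisotropic, as for plane waves in $\RR^n$. To our knowledge the stability of these patterns against bounded perturbations has been open, for partial differential equations as well as for neural fields.

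In this paper we prove it, in any dimension and for any number of neutral modes that share a group velocity (Theorem \ref{thm:main}). Two ideas are borrowed. The first is to absorb the displacement in a change of coordinates \cite{DSSS,JNRZ}. The second is to measure its gradient in the Carleson norm that Koch and Tataru \cite{KT} introduced for the Navier--Stokes equations and that Koch and Lamm \cite{KL} used for geometric flows. The main work is to prove an estimate in this norm for a periodic integral operator that has neither a maximum principle nor a symmetric structure. We treat the equation as a convolution equation in space-time, so the infinite delay requires no phase space.

The paper is organised as follows. In \S\ref{sec:setting} we rewrite \eqref{NF}, state the principle of linearised (in)stability and introduce the function spaces. The linear estimate is proved in \S\ref{sec:resolvent} and the nonlinear theorems in \S\ref{sec:nonlinear}. In \S\ref{sec:bif} we verify the spectral hypotheses at Hopf and Turing bifurcations. The scope of the results is discussed in \S\ref{sec:discussion}.

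\section{Functional analytic setting}\label{sec:setting}

\subsection{Basic definitions and assumptions}
We write $z=(t,x)\in\RR^{1+n}$. Convolutions and derivatives $D$ of functions of $z$ are taken in all $1+n$ variables. The following hypotheses are in force throughout.
\begin{itemize}
\item[($\mathrm H_J$)] Each $J_{ij}$ has bounded variation, and for some $\eta>0$ the function $e^{\eta|x|}$ is integrable with respect to $|J_{ij}|\,dx$ and to the variation of $J_{ij}$.
\item[($\mathrm H_S$)] The map $S:\RR^p\to\RR^p$ is smooth, with bounded derivatives of every positive order. In \eqref{NF} it has the components $S_j(V_j)$.
\item[($\mathrm H_\tau$)] Each $\tau_{ij}$ is non-negative and Lipschitz continuous.
\end{itemize}
Define the matrix valued kernel $\pi$ by
\[
\pi_{ij}(t,x):=J_{ij}(x)\,e^{-\alpha_i(t-\tau_{ij}(x))}\,\mathbf 1_{t>\tau_{ij}(x)}.
\]
It arises from $J_{ij}(x)e^{-\alpha_it}\mathbf 1_{t>0}$ by a bi-Lipschitz shear. After decreasing $\eta$ we may thus assume that $\eta\le\min\alpha_i$ and that $e^{\eta|z|}$ is integrable with respect to $|\pi|\,dz$ and $|D\pi|$. Except in Lemma \ref{lem:reduction} we use only the following weaker property.
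\begin{itemize}
\item[($\mathrm H_\pi$)] The kernel $\pi$ vanishes for $t<0$, its derivative is a measure on $\RR^{1+n}\setminus\{0\}$, and
\[
\int e^{\eta|z|}|\pi|\,dz+\int e^{\eta|z|}|z|\,d|D\pi|<\infty.
\]
\end{itemize}

\begin{definition}
A {\bf pattern} is a non-constant $C^2$ solution $V_0$ of $V_0=\pi*S(V_0)$ that is periodic with respect to a lattice $\Gamma\subset\RR^{1+n}$ of full rank. A {\bf forcing of size} $\eps$ is a Lipschitz function $F:\RR^{1+n}\to\RR^p$ that vanishes for $t\le0$ and satisfies $|F|+|DF|\le\eps e^{-\eta t}$. \hfill$\lozenge$
\end{definition}

A pattern may be constant in some directions. Hence steady periodic states, plane waves and spatially uniform oscillations are all patterns. We study the integral equation
\begin{equation}\tag{IE}\label{IE}
V=\pi*S(V)+F\ \text{ on }\RR^{1+n},\qquad V=V_0\ \text{ for }t<0.
\end{equation}
Both \eqref{NF} and \eqref{IE} have a unique solution that is bounded on each half-space $t\le T$. This follows from the contraction principle in the norm $\sup e^{-st}|\cdot|$ with $s$ large.

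\begin{lemma}\label{lem:reduction}
Let $V$ solve \eqref{NF} and put $\eps:=\sup_{t\le0,\,x}|\phi-V_0|$. There is a forcing $F$ of size $C\eps$ such that the solution of \eqref{IE} differs from $V$ by at most $C\eps e^{-\eta t}$ for $t\ge0$. If $\phi-V_0\to0$ as $|x|\to\infty$ for each $t$, then the same is true of $F$.
\end{lemma}
\begin{proof}
For $t\ge0$ the $i$th component of $V-\pi*S(V)$ is annihilated by $\partial_t+\alpha_i$, and at $t=0$ it is $O(\eps)$. Let $V^1$ equal $V$ for $t\ge0$ and $V_0$ for $t<0$. Then $F^1:=V^1-\pi*S(V^1)$ vanishes for $t<0$, while for $t\ge0$
\[
|F^1|\le|V-\pi*S(V)|+|\pi*(S(V)-S(V^1))|\le C\eps e^{-\eta t}.
\]
The function $V^2:=V^1-F^1$ solves \eqref{IE} with $F:=\pi*(S(V^1)-S(V^2))$. Since $|S(V^1)-S(V^2)|\le C|F^1|$, the bounds on $\pi$ and $D\pi$ show that $F$ has size $C\eps$. The last claim follows by dominated convergence.
\end{proof}

\begin{remark}\label{rem:pde}
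Equation \eqref{IE} also covers $\partial_tu+\mathcal Au=f(u)$, where $f$ is smooth and $\mathcal A$ is either $-\diag(d_i)\nabla^2$ with $d_i>0$ or the Swift--Hohenberg operator $(1+\nabla^2)^2$. Let $\pi$ be the fundamental solution of $\partial_t+1+\mathcal A$ and let $S(u)=u+f(u)$ near the range of $V_0$. Then ($\mathrm H_\pi$) holds, because $\int e^{\eta|z|}|z||D\pi|\,dx$ is $O(t^{-3/4})$ as $t\downarrow0$ and decays exponentially as $t\to\infty$. If $u(0,\cdot)$ is uniformly $\eps$-close to $V_0(0,\cdot)$, then $u-V_0$ and its derivatives are $O(\eps)$ for $1\le t\le2$. Interpolating smoothly in $t$ between $V_0$ for $t\le1$ and $u$ for $t\ge2$ gives a solution of \eqref{IE} with a forcing of size $C\eps$. \hfill$\lozenge$
\end{remark}

\subsection{The principle of linearised stability}
Fix a pattern $V_0$ and put
\[
A:=DS(V_0),\qquad My:=\pi*(Ay),\qquad e_{\lambda,k}(z):=e^{\lambda t+ik\cdot x}.
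\]
For a kernel such as $\pi$ we write $\hat\pi(\lambda,k):=\int\pi\,e_{\lambda,k}^{-1}\,dz$. Let $\Gamma^*$ be the lattice of frequencies of $\Gamma$-periodic functions. On $H:=L^2(\RR^{1+n}/\Gamma;\CC^p)$ we define the {\bf characteristic operator}
\[
\Delta(\lambda,k)q:=q-e_{\lambda,k}^{-1}M(e_{\lambda,k}q).
\]
It is holomorphic in $(\lambda,k)$ near $\{\RE\lambda\ge0\}\times\RR^n$. The operator $I-\Delta$ is multiplication by $A$, followed by the Fourier multiplier $\hat\pi(\lambda+i\omega^*,k+k^*)$, where $(\omega^*,k^*)\in\Gamma^*$. By the Riemann--Lebesgue lemma it is compact, so $\Delta$ is Fredholm of index zero. We call $(\lambda,k)$ {\bf trivial} if $\lambda=i\omega$ with $(\omega,k)\in\Gamma^*$. At trivial points $\Delta$ is singular because of translation invariance.

\begin{definition}
The pattern $V_0$ is {\bf diffusively stable} if the following hold.
\begin{itemize}
\item[(D1)] $\Delta(\lambda,k)$ is invertible at all non-trivial points with $\RE\lambda\ge0$ and $k\in\RR^n$.
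\item[(D2)] The nullspace of $\Delta(0,0)$ is $\{DV_0\,a:a\in\CC^{1+n}\}$.
\item[(D3)] There is $c\in\RR^n$ such that, for small $(\lambda,k)\ne0$ with $\RE\lambda\ge0$ and $k\in\RR^n$,
\[
\|\Delta(\lambda,k)^{-1}\|\le\frac{C}{|\lambda+ic\cdot k|+|k|^2}.\tag*{$\lozenge$}
\]
\end{itemize}
\end{definition}

For a one-dimensional nullspace, (D3) is the usual requirement that the critical root is simple and equals $-ic\cdot k$ plus a negative definite quadratic form in $k$, up to $O(|k|^3)$. For a larger nullspace it also requires that all neutral modes have the same group velocity $c$.

\begin{theorem}[Stability]\label{thm:main}
Assume \textup{($\mathrm H_\pi$)} and \textup{($\mathrm H_S$)}, and let $V_0$ be diffusively stable. There exist $\eps_0,C>0$ such that the solution $V$ of \eqref{IE} with any forcing of size $\eps\le\eps_0$ has the following properties.
\begin{itemize}
\item[(i)] $|V-V_0|\le C\eps$ on $\RR^{1+n}$.
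\item[(ii)] There is a smooth $\xi:\RR^{1+n}\to\RR^{1+n}$ with $|\xi|\le C\eps$ such that, for $t\ge0$,
\[
|V(z)-V_0(z+\xi(z))|+|D\xi(z)|\le\frac{C\eps}{\sqrt{1+t}}.
\]
\item[(iii)] If $F\to0$ as $|x|\to\infty$ for each $t$, then $\sup_x|V-V_0|\to0$ as $t\to\infty$.
\end{itemize}
\end{theorem}

Together with Lemma \ref{lem:reduction} this gives

\begin{corollary}\label{cor:NF}
Let $V_0$ be a diffusively stable pattern of \eqref{NF}. If $\eps=\sup_{t\le0,\,x}|\phi-V_0|$ is sufficiently small, then the solution of \eqref{NF} satisfies \textup{(i)} and \textup{(ii)}. If also $\phi-V_0\to0$ as $|x|\to\infty$ for each $t$, then it converges uniformly to $V_0$.
\end{corollary}

The complementary statement is easier.

\begin{theorem}[Instability]\label{thm:unstable}
Suppose that $\Delta(\lambda,k)$ is singular for some $\RE\lambda>0$ and $k\in\RR^n$. Then $V=\pi*S(V)$ has a solution $V\ne V_0$ on $\{t<0\}$ with $\sup_x|V-V_0|\to0$ as $t\to-\infty$. In particular, solutions of \eqref{NF} with histories arbitrarily close to $V_0$ leave a fixed uniform neighbourhood of $V_0$.
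\end{theorem}

The substitution $x\mapsto x-ct$ preserves ($\mathrm H_\pi$) and the assertions of Theorem \ref{thm:main}. In proving that theorem we therefore assume $c=0$.

\subsection{Choosing the function spaces}
For a measurable function $f$ on $\RR^{1+n}$ let
\[
f^\sharp(z):=\esssup_{|z'-z|<1}|f(z')|,\qquad f^*(z):=\esssup_{z'}e^{-\eta|z-z'|/8}|f(z')|.
\]
With $Q_R(x_0):=\{|t|<R^2,\ |x-x_0|<R\}$ we define Banach spaces $Y$ and $X$ by
\[
\|f\|_Y:=\sup_z\,(1+|t|)f^\sharp(z)+\sup_{R\ge1,\,x_0}\frac1{R^{n}}\int_{Q_R(x_0)}f^\sharp\,dz,\qquad\|g\|_X:=\bigl\||g|^2\bigr\|_Y^{1/2}.
\]
These are large scale versions of the norms in \cite{KT,KL}. The function $1/(1+|t|)$ does not belong to $Y$, and this is how the logarithmic divergence is avoided. Let $Y_+$ consist of those $f\in Y$ that vanish for $t<0$. Let $Y_0\subset Y_+$ and $X_0\subset X$ be the closed subspaces on which the norm of $f\mathbf 1_{|z|>N}$ tends to zero as $N\to\infty$.

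\begin{lemma}\label{lem:spaces}
We have $\|g_1g_2\|_Y\le\|g_1\|_X\|g_2\|_X$ and $\|f\|_X\le\|f\|_Y$. Moreover, $\|f^*\|\le C\|f\|$ in both $X$ and $Y$, and $f\mapsto f^*$ preserves $X_0$.
\end{lemma}
\begin{proof}
The first two inequalities follow from the Cauchy--Schwarz inequality and $\|f\|_\infty\le\|f\|_Y$. Translation by $j\in\RR^{1+n}$ has norm at most $C(1+|j|)^{n}$ on $Y$, and
\[
(f^*)^\sharp\le C\sum_je^{-\eta|j|/8}f^\sharp(\cdot+j),
\]
where $j$ runs through a sufficiently fine lattice. This gives the bound in $Y$. For $X$, apply the same argument to $|f|^2$ with $\eta/4$ in place of $\eta/8$. Finally, if $f$ has compact support then $f^*$ decays exponentially, and the last claim follows by approximation.
\end{proof}

We need two potential estimates. Put
\[
\br z:=1+|t|^{1/2}+|x|,\qquad\cG(t,x):=t^{-n/2}\bigl(1+|x|/\sqrt t\bigr)^{-n-1}\mathbf 1_{t>0}.
\]

\begin{lemma}\label{lem:potential}
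Let $\|f\|_Y\le1$.
\begin{itemize}
\item[(i)] If $f$ vanishes for $t<-r$, where $r\ge0$, then $\cG*|f|\le C_r$.
\item[(ii)] The integral $\int\br{z-z'}^{-n-1}|f(z')|\,dz'$ is at most $C(1+|t|)^{-1/2}$. If $R\ge\frac12(1+|t|)^{1/2}$, then the region $\br{z-z'}\ge R$ contributes at most $C/R$ to it.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Since $\int\cG\,dx$ is constant for $t>0$, the claim is clear for $t\le r+1$. For larger $t$, the times $t'>t/2$ contribute at most $C\int_{t/2}^tdt'/t'$. For $-r<t'\le t/2$ we have $\cG(t-t',\cdot)\le C\cG(t,\cdot)$. Cover this strip by the cylinders $Q_{\sqrt t}(x+j\sqrt{t/n})$, $j\in\ZZ^n$. The $j$th cylinder contributes at most $C(1+|j|)^{-n-1}$, which is summable.

(ii) For $R'\ge R$ the shell $R'\le\br{z-z'}<2R'$ lies in $Q_{CR'}(x)$, so it contributes at most $C/R'$. Summing over dyadic shells proves the second claim. Now take $R=\frac12(1+|t|)^{1/2}$. On the set $\br{z-z'}<R$ we have $|f|\le CR^{-2}$, and the integral of $\br{z-z'}^{-n-1}$ over this set is at most $CR$.
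\end{proof}

\section{Resolvents and spectra}\label{sec:resolvent}
In this section $V_0$ is diffusively stable with $c=0$. We write $\rho^2:=|\lambda|+|k|^2$.

\subsection{Spectral structure}
Let $\ell$ be the dimension of the nullspace of $\Delta(0,0)$. We identify $\CC^\ell$ with a subspace of $\CC^{1+n}$, spanned by real vectors, that is mapped bijectively onto this nullspace by $a\mapsto DV_0\,a$.

\begin{lemma}\label{lem:structure}
Near the origin there are holomorphic operators $E:H\to H$, $E_+:\CC^\ell\to H$, $E_-:H\to\CC^\ell$ and a holomorphic $\ell\times\ell$ matrix $m$ such that
\begin{equation}\label{eq:grushin}
\Delta^{-1}=E+E_+m^{-1}E_-,\qquad m(\lambda,k)=\lambda+\cD(k)+O\bigl(|\lambda|^2+|k|\rho^2\bigr).
\end{equation}
Here $E_+(0)a=DV_0\,a$, and $E_-(0)q$ is the mean of $\Theta q$ for a real, $\Gamma$-periodic, locally square integrable matrix function $\Theta$. The entries of $\cD$ are real quadratic forms. For $\RE\lambda\ge0$ and real $k$ we have $\|(\lambda+\cD(k))^{-1}\|\le C\rho^{-2}$, and near the origin also $\|m^{-1}\|\le C\rho^{-2}$.
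\end{lemma}
\begin{proof}
Choose real operators $R_+:H\to\CC^\ell$ and $R_-:\CC^\ell\to H$ such that $R_+(DV_0\,a)=a$ and the range of $R_-$ is complementary to that of $\Delta(0,0)$. Near the origin we can define
\[
\begin{bmatrix}E&E_+\\E_-&-m\end{bmatrix}:=\begin{bmatrix}\Delta&R_-\\R_+&0\end{bmatrix}^{-1}.
\]
Then $m(0)=0$ and $E_+(0)a=DV_0\,a$. Wherever $\Delta$ is invertible, the first formula in \eqref{eq:grushin} holds and $m^{-1}=R_+\Delta^{-1}R_-$. So (D3) gives the bound on $m^{-1}$.

Let $\lambda m_0+m_1(k)$ be the linear part of $m$. Apply the bound at $(s\lambda,sk)$ and let $s\downarrow0$. This shows that
\[
\|(\lambda m_0+m_1(k))^{-1}\|\le C/|\lambda|
\]
for all real $k$ and all $\lambda\ne0$ with $\RE\lambda\ge0$. Changing the sign of $(\lambda,k)$ extends this to all $\lambda\ne0$. In particular $m_0$ is invertible. By Liouville's theorem $\lambda(\lambda m_0+m_1(k))^{-1}$ is constant in $\lambda$, so $m_1=0$.

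After multiplying $m$ and $E_-$ on the left by $m_0^{-1}$ we obtain the expansion in \eqref{eq:grushin}. The bound on $(\lambda+\cD(k))^{-1}$ follows from the scaling $(s^2\lambda,sk)$. The reality statements follow from $\overline{\Delta(\lambda,k)q}=\Delta(\bar\lambda,-k)\bar q$.
\end{proof}

For $k\ne0$ the eigenvalues of $\cD(k)$ thus have positive real part, and $e^{-\cD(k)}$ is a Schwartz function. Let $G(t,\cdot)$ be the inverse Fourier transform of $e^{-t\cD(k)}\mathbf 1_{t>0}$. Then $G$ is real, $\hat G=(\lambda+\cD(k))^{-1}$ and, by scaling, $|G|\le C\cG$.

\subsection{Decomposition of the resolvent}
For large $s$ the operator $M$ is a contraction on $e^{st}L^\infty$ and on $e^{st}L^2$. Hence $(I-M)^{-1}=\sum M^j$ is defined on $Y_+$. Fix a smooth, compactly supported $\chi\ge0$ with integral one that vanishes for $t\le0$, and set
\[
\Psi f:=G*\chi*(\Theta f),\qquad Wf:=(I-M)^{-1}f-DV_0\,\Psi f.
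\]
Thus $\Psi f$ is the displacement of the pattern caused by $f$, and $Wf$ is the remainder. For $f\in Y_+$ both vanish when $t<0$, and $\Psi f$ is smooth. The key result of this section is

\begin{proposition}\label{prop:linear}
For every $f\in Y_+$,
\[
\|\Psi f\|_\infty+\|D\Psi f\|_X+\|Wf\|_X\le C\|f\|_Y.
\]
If $f\in Y_0$, then $D\Psi f,Wf\in X_0$ and $\sup_x|\Psi f|\to0$ as $t\to\infty$.
\end{proposition}

In the next two lemmas $B$ denotes either $W$ or a space-time derivative $\partial^\beta\Psi$ with $|\beta|\ge1$. These operators commute with translations by $\Gamma$. Their symbols $B(\lambda,k)=e_{\lambda,k}^{-1}Be_{\lambda,k}$ act on $H$ and extend to $\RE\lambda>0$. Indeed, $W(\lambda,k)=\Delta(\lambda,k)^{-1}-DV_0\Psi(\lambda,k)$ and
\begin{equation}\label{eq:Psisymbol}
\Psi(\lambda,k)q=\sum_{\zeta=(\omega^*,k^*)\in\Gamma^*}(\hat G\hat\chi)(\lambda+i\omega^*,k+k^*)\,(\Theta q)_\zeta\,e^{i\zeta\cdot z},
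\end{equation}
where $(\Theta q)_\zeta$ is a Fourier coefficient. For $\partial^\beta\Psi$ each term acquires the factor $((\lambda,ik)+i\zeta)^\beta$. From now on $\lambda=s+i\omega$.

\begin{lemma}\label{lem:symbol}
Uniformly for small $s>0$, the symbol $B(s+i\omega,k)$ and its derivatives are bounded on compact sets of $(\omega,k)$ disjoint from $\Gamma^*$. Near the origin, for all $j$ and all multi-indices $\nu$,
\begin{equation}\label{eq:symbol}
\|B(\lambda,k)\|\le C\Bigl(1+\frac{|k|}{\rho^2}\Bigr),\qquad\|\partial_\omega^j\partial_k^\nu B(\lambda,k)\|\le C_{j\nu}\,\rho^{-1-2j-|\nu|}.
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from (D1) and the rapid decay of $\hat\chi$. Near the origin, the terms of \eqref{eq:Psisymbol} with $\zeta\ne0$ have a smooth sum. Up to a smooth function, $W(\lambda,k)$ therefore equals
\[
E_+m^{-1}E_--\hat\chi\,E_+(0)(\lambda+\cD(k))^{-1}E_-(0).
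\]
Here $E_\pm-E_\pm(0)$ and $\hat\chi-1$ are $O(|\lambda|+|k|)$. By \eqref{eq:grushin}, the difference of the two inverse matrices is $O(\rho^{-4}(|\lambda|^2+|k|\rho^2))$. This gives the first bound for $W$. For $\partial^\beta\Psi$ it follows from the factor $(\lambda,ik)^\beta$.

On a complex polydisc about $(\lambda,k)$ with radii $\delta\rho^2$ in $\lambda$ and $\delta\rho$ in $k$, the matrices $m$ and $\lambda+\cD(k)$ vary by $O(\delta\rho^2)$. For small fixed $\delta$ their inverses remain $O(\rho^{-2})$. The singular part of $B$ is then holomorphic and $O(\rho^{-1})$ on the polydisc, and Cauchy's estimates give the second bound.
\end{proof}

Let $\Omega$ be a fundamental parallelepiped of $\Gamma$. For $\gamma=(\gamma_t,\gamma_x)\in\Gamma$ let $f_\gamma\in L^2(\Omega)$ be the restriction of $f(\cdot+\gamma)$. Then
\[
(Bf)_\gamma=\sum_{\gamma'}B_{\gamma-\gamma'}f_{\gamma'}
\]
for certain bounded operators $B_\gamma$ on $L^2(\Omega)$. This holds for compactly supported $f$, and by dominated convergence for $f\in Y_+$. For large $s$, taking Fourier series over $\Gamma$ in $e^{st}L^2$ gives
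\begin{equation}\label{eq:blocks}
B_\gamma=\int_{\RR^{1+n}/\Gamma^*}e_{\lambda,k}(\gamma)\,\tilde B(\lambda,k)\,d\omega\,dk,\qquad\tilde B:=e_{\lambda,k}B(\lambda,k)e_{\lambda,k}^{-1},
\end{equation}
where the measure is normalised and $\tilde B$ acts on $L^2(\Omega)$. The integrand is $\Gamma^*$-periodic and, by (D1), holomorphic in $\lambda$ for $s>0$. Its $s$-derivative is therefore a multiple of its $\omega$-derivative and integrates to zero. Hence \eqref{eq:blocks} holds for every $s>0$. Since $\Omega$ is bounded, $\tilde B$ satisfies the estimates of Lemma \ref{lem:symbol}.

\begin{lemma}\label{lem:kernel}
We have $\|B_\gamma\|\le C\br\gamma^{-n-1}$. For compactly supported $f\in Y_+$,
\begin{equation}\label{eq:L2}
\|Bf\|_{L^2}^2\le C\|f\|_Y\|f^\sharp\|_{L^1}.
\end{equation}
\end{lemma}
\begin{proof}
The part of \eqref{eq:blocks} away from the origin decays rapidly in $\gamma$. Split the rest by a smooth partition of unity into pieces where $|\omega|+|k|^2$ is comparable to $4^{-l}$, $l\ge0$. The $l$th piece has measure $O(2^{-l(n+2)})$. By \eqref{eq:symbol} and integration by parts it contributes at most
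\[
C\,2^{-l(n+1)}\bigl(1+2^{-l}\br\gamma\bigr)^{-n-2}
\]
to $e^{-s\gamma_t}\|B_\gamma\|$. Sum over $l$ and let $s\downarrow0$ to obtain the first claim.

For the second, put $\check f:=\sum_\gamma e_{\lambda,k}(\gamma)^{-1}f_\gamma$ and observe that
\[
\frac{|k|^2}{\rho^4}\le\RE\frac1{\lambda+|k|^2}.
\]
Choose a neighbourhood $U$ of the origin on which \eqref{eq:symbol} holds and $|\hat\chi(i\omega,k)|\ge\frac12$. Parseval's identity gives
\[
\sum_\gamma e^{-2s\gamma_t}\|(Bf)_\gamma\|^2\le C\sum_\gamma\|f_\gamma\|^2+C\int_U\RE\frac1{\lambda+|k|^2}\,\|\check f\|^2\,d\omega\,dk.
\]
The first term is at most $C\|f\|_\infty\|f^\sharp\|_{L^1}$. To treat the second, consider the $L^2(\Omega)$-valued function
\[
u(z):=\sum_\gamma\chi(z-\gamma)e^{-s\gamma_t}f_\gamma,
\]
whose Fourier transform is $\hat\chi(i\omega,k)\check f$. Replace $\check f$ by this transform and extend the non-negative integrand to $\RR^{1+n}$. Now $(\lambda+|k|^2)^{-1}$ is the transform of $e^{-st}$ times the scalar heat kernel, which is at most $C\cG$. By Plancherel's theorem the second term is at most
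\[
C\int\|u\|\,(\cG*\|u\|)\,dz.
\]
We have $\|u\|\le Cf^*$ and $\int\|u\|\,dz\le C\|f^\sharp\|_{L^1}$. Moreover, $u$ vanishes for $t<-r$, with $r$ depending only on $\Omega$. Lemmas \ref{lem:spaces} and \ref{lem:potential}(i) give $\cG*\|u\|\le C\|f\|_Y$. Letting $s\downarrow0$ proves \eqref{eq:L2}.
\end{proof}

To pass from local $L^2$ bounds to pointwise bounds we split $M=M_1+M_2$, where $M_1$ has the kernel $\pi\mathbf 1_{|\pi|+|z|\le N}$ in place of $\pi$. Write $y^\flat(z)$ for the $L^2$ norm of $y$ on the unit ball about $z$, and let $L^2_{\rm ul}$ be the space normed by $\sup y^\flat$. Fix $N$ so large that $M_2$ has norm at most $\frac12$ on $X$, and on $e^{st}L^\infty$ and $e^{st}L^2_{\rm ul}$ for all $s\ge0$. If $y$ belong to one of these spaces, then
\begin{equation}\label{eq:split}
y=My+f\quad\Longrightarrow\quad y=\sum_{j\ge0}M_2^j(M_1y+f),\qquad|M_1y|\le C(y^\flat)^*.
\end{equation}
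Also, $M_1$ maps $e^{st}L^2_{\rm ul}$ boundedly into $e^{st}L^\infty$.

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Let $\|f\|_Y\le1$ and put $\psi:=\Psi f$, $w:=Wf$. The function $\chi*(\Theta f)$ vanishes for $t<0$ and is bounded by $Cf^*$. So $\|\psi\|_\infty\le C$ by Lemma \ref{lem:potential}(i).

Next we show that $\|(Bf)^\flat\|_X\le C$. By the first part of Lemma \ref{lem:kernel},
\begin{equation}\label{eq:pointwise}
\bigl((Bf)^\flat\bigr)^\sharp(z)\le C\int\br{z-z'}^{-n-1}f^\sharp(z')\,dz',
\end{equation}
and this is at most $C(1+|t|)^{-1/2}$ by Lemma \ref{lem:potential}(ii). Given a cylinder $Q_R(x_0)$, write $f=f_1+f_2$, with $f_1$ the restriction of $f$ to $Q_{10R}(x_0)$. By \eqref{eq:L2}, the integral of the square of $((Bf_1)^\flat)^\sharp$ over all of $\RR^{1+n}$ is at most $CR^n$. By \eqref{eq:pointwise} and Lemma \ref{lem:potential}(ii), we have $((Bf_2)^\flat)^\sharp\le C/R$ on $Q_R(x_0)$, a set of measure $CR^{n+2}$. This proves the claim.

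Applying the claim to $\partial^\beta\Psi$ for $1\le|\beta|\le n+2$ and using Sobolev's inequality, we find $\|D\psi\|_X\le C$. Since $DV_0=\pi*(A\,DV_0)$, we have
\begin{equation}\label{eq:commutator}
(I-M)(DV_0\,\psi)(z)=\int\pi(y)\,(A\,DV_0)(z-y)\bigl(\psi(z)-\psi(z-y)\bigr)\,dy,
\end{equation}
which is bounded by $C(D\psi)^*(z)$. Now $w=Mw+f-(I-M)(DV_0\,\psi)$ and $\|w^\flat\|_X\le C$. Hence \eqref{eq:split} and Lemma \ref{lem:spaces} give $\|w\|_X\le C$.

If $f$ has compact support, then $\psi=O(t^{-n/2})$ and \eqref{eq:pointwise} is $O(\br z^{-n-1})$. The function $\br z^{-n-1}$ lies in $X_0$, and the steps of the previous paragraph preserve $X_0$. The statement for $Y_0$ follows by approximation.
\end{proof}

\section{Nonlinear stability and instability}\label{sec:nonlinear}

\subsection{The equation in modulated coordinates}
Let $\psi:\RR^{1+n}\to\RR^{1+n}$ be smooth with $|D\psi|\le\frac12$, so that $\Phi:=\mathrm{id}+\psi$ is a diffeomorphism. In the coordinates given by $\Phi$, convolution with $\pi$ becomes
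\begin{equation}\label{eq:Pi}
\begin{aligned}
\Pi_\psi g(z)&:=\int\pi(y)\,g\bigl(\Phi^{-1}(\Phi(z)-y)\bigr)\,dy\\
&\phantom:=\int\pi\bigl(\Phi(z)-\Phi(z')\bigr)\,g(z')\det D\Phi(z')\,dz'.
\end{aligned}
\end{equation}
If we write $V\circ\Phi=V_0+w$, then the equation $V=\pi*S(V)+F$ is equivalent to
\begin{equation}\label{eq:modulated}
(I-M)(w-DV_0\,\psi)=N(\psi,w)+F\circ\Phi,
\end{equation}
where
\[
N(\psi,w):=\Pi_\psi S(V_0+w)-V_0-Mw-(I-M)(DV_0\,\psi).
\]
The point of these coordinates is that $N$ is controlled by $D\psi$ and $w$ alone, with no loss of derivatives.

\begin{lemma}\label{lem:nonlinear}
For $i=1,2$ let $\psi_i$ be as above and let $w_i$ be bounded. Put $a:=\sum_i(|D\psi_i|+|w_i|)$ and $b:=|D\psi_1-D\psi_2|+|w_1-w_2|$. Then
\[
|N(\psi_1,w_1)-N(\psi_2,w_2)|\le C\,a^*b^*.
\]
\end{lemma}
\begin{proof}
Put $g_0:=S(V_0)$ and $R(w):=S(V_0+w)-g_0-Aw$. Then
\[
N=N_1(\psi)+(\Pi_\psi-\Pi_0)(Aw)+\Pi_\psi R(w),\qquad N_1(\psi):=\Pi_\psi g_0-V_0-(I-M)(DV_0\,\psi).
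\]
For fixed $z$ and $y$, let $\bar a$ and $\bar b$ be the essential suprema of $a$ and $b$ on the ball of radius $2|y|$ about $z$. Then $\bar a\bar b\le e^{\eta|y|/2}a^*(z)b^*(z)$. This ball contains $Z_i:=\Phi_i^{-1}(\Phi_i(z)-y)$, and
\[
h_i:=Z_i-(z-y)=\psi_i(z)-\psi_i(Z_i).
\]
Hence $|h_i|\le2|y|\bar a$. Also $|h_1-h_2|\le2|y|\bar b+\frac12|h_1-h_2|$, so $|h_1-h_2|\le4|y|\bar b$. By \eqref{eq:commutator}, with $z'=z-y$,
\begin{align*}
N_1(\psi_i)(z)=\int\pi(y)\Bigl\{&\bigl[g_0(z'+h_i)-g_0(z')-Dg_0(z')h_i\bigr]\\
&+Dg_0(z')\bigl[\psi_i(z')-\psi_i(z'+h_i)\bigr]\Bigr\}\,dy.
\end{align*}
Between $i=1$ and $i=2$, the first bracket changes by at most $C|y|^2\bar a\bar b$, and the second by at most $\bar b|h_1|+\bar a|h_1-h_2|\le C|y|\bar a\bar b$. By ($\mathrm H_\pi$) this proves the estimate for $N_1$.

For the other two terms we claim that, for bounded $g$,
\begin{equation}\label{eq:Pidiff}
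|(\Pi_{\psi_1}-\Pi_{\psi_2})g|\le C\,(D\psi_1-D\psi_2)^*\,g^*.
\end{equation}
Suppose first that $\pi$ is smooth, and differentiate the second formula in \eqref{eq:Pi} along the segment from $\psi_2$ to $\psi_1$. With $y=\Phi(z)-\Phi(z')$ we have $|z-z'|\le2|y|$, and the derivative of the integrand is at most
\[
C\bigl(|y||D\pi(y)|+|\pi(y)|\bigr)\,e^{\eta|y|/2}\,(D\psi_1-D\psi_2)^*(z)\,g^*(z).
\]
Changing variables from $z'$ to $y$ gives \eqref{eq:Pidiff}. A general $\pi$ is approximated in $L^1$ by cutting off near the origin and mollifying, which keeps the integrals in ($\mathrm H_\pi$) bounded. This proves the claim.

The difference of the remaining terms equals
\[
(\Pi_{\psi_1}-\Pi_{\psi_2})\bigl(Aw_1+R(w_1)\bigr)+(\Pi_{\psi_2}-\Pi_0)A(w_1-w_2)+\Pi_{\psi_2}\bigl(R(w_1)-R(w_2)\bigr).
\]
To the first two summands we apply \eqref{eq:Pidiff}, noting that $|R(w_1)|\le Ca$. Since $|R(w_1)-R(w_2)|\le Cab$, the third is at most $C\int|\pi(y)|\bar a\bar b\,dy$.
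\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
For real valued $f\in Y_+$ of small norm, put $\psi:=-\Psi f$ and $w:=Wf$. By Proposition \ref{prop:linear} we have $|D\psi|\le\frac12$. The left-hand side of \eqref{eq:modulated} equals $f$, so it suffices to find a fixed point of
\[
\mathcal T(f):=N(\psi,w)+F\circ\Phi.
\]
The diffeomorphism $\Phi$ is the identity on $\{t\le0\}$, and $\pi$ vanishes for $t<0$. Hence $\mathcal T(f)$ vanishes for $t<0$. Moreover,
\[
|F\circ\Phi_1-F\circ\Phi_2|\le C\eps e^{-\eta t}\mathbf 1_{t>0}\,\|\psi_1-\psi_2\|_\infty,
\]
and $e^{-\eta t}\mathbf 1_{t>0}$ belongs to $Y$. Lemmas \ref{lem:spaces} and \ref{lem:nonlinear} and Proposition \ref{prop:linear} now give
\[
\|\mathcal T(0)\|_Y\le C_1\eps,\qquad\|\mathcal T(f_1)-\mathcal T(f_2)\|_Y\le C\bigl(\eps+\|f_1\|_Y+\|f_2\|_Y\bigr)\|f_1-f_2\|_Y.
\]
For small $\eps$ the map $\mathcal T$ is thus a contraction of the ball of radius $2C_1\eps$ in $Y_+$. Its fixed point yields a bounded solution $(V_0+w)\circ\Phi^{-1}$ of \eqref{IE}, which by uniqueness is $V$. We have
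\[
\|\psi\|_\infty\le C\eps,\qquad|D\psi|+|w|\le C\eps(1+|t|)^{-1/2}.
\]
With $\xi:=\Phi^{-1}-\mathrm{id}=-\psi\circ\Phi^{-1}$, this proves (i) and (ii).

Under the hypothesis of (iii), $e^{\eta t/2}F$ vanishes at infinity, so $F\circ\Phi\in Y_0$. By Lemma \ref{lem:nonlinear} and the last statement of Proposition \ref{prop:linear}, $\mathcal T$ preserves $Y_0$. The fixed point therefore lies in $Y_0$, and $\psi\to0$ uniformly as $t\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:unstable}}
The singular points of $\Delta$ with $\RE\lambda\ge0$ form a closed set. It is invariant under shifts by trivial points, and $\RE\lambda$ is bounded on it. Let $s_0>0$ be the maximum of $\RE\lambda$. Taking the real part of a Bloch wave $e_{\lambda,k}q$ with $\RE\lambda=s_0$, we obtain a solution of $y_0=My_0$ that does not vanish identically on any half-space $t<-T$ and is not $o(e^{s_0t})$ as $t\to-\infty$. By \eqref{eq:split} we may assume $|y_0|\le e^{s_0t}$.

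On $\RE\lambda=2s_0$ the symbol $\Delta^{-1}$ is smooth, so its Fourier coefficients, as in \eqref{eq:blocks}, are summable. Hence $I-M$ is invertible on $e^{2s_0t}L^2_{\rm ul}$ and, by \eqref{eq:split}, on $e^{2s_0t}L^\infty$. With $R$ as in the proof of Lemma \ref{lem:nonlinear} and $\delta$ small, the map
\[
y_1\mapsto(I-M)^{-1}\,\pi*\bigl(\mathbf 1_{t<0}R(\delta y_0+y_1)\bigr)
\]
is a contraction of the ball of radius $\delta$ in $e^{2s_0t}L^\infty$. Its fixed point gives the required solution $V_0+\delta y_0+y_1$. For the last statement, translate this solution by elements $\gamma\in\Gamma$ with $\gamma_t\to\infty$. \qed

\section{Local bifurcations on unbounded domains}\label{sec:bif}

\subsection{Preliminaries}\label{sec:prelim}
We now take $p=1$, $S(0)=0$ and $S'(0)=1$. We assume that $\pi$ depends on $x$ only through $|x|$ and consider
\[
V=(1+\mu)\,\pi*S(V),
\]
where $1+\mu$ is the gain relative to its critical value. At $\mu=0$ the characteristic function of the zero solution is $L:=1-\hat\pi$. For \eqref{NF},
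\[
L(\lambda,k)=1-\frac1{\lambda+\alpha}\int_{\RR^n}J(x)e^{-\lambda\tau(x)-ik\cdot x}\,dx.
\]
We verify diffusive stability by a Lyapunov--Schmidt reduction of the Bloch problem, in the manner of Mielke \cite{Mielke}. For a small pattern put $A:=(1+\mu)S'(V_0)$ and $P:=A^{-1}-1$. Then
\[
\Delta(\lambda,\sigma)A^{-1}=L+P,
\]
where $L$ multiplies the mode with frequency $(\omega^*,k^*)$ by $L(\lambda+i\omega^*,\sigma+k^*)$, and $P$ is a small multiplication operator.

Our patterns are constant in some directions, to which we assign arbitrary periods. The operator $\Delta$ is then a direct sum of shifted copies of its restriction to functions that are constant in these directions. Since $\Delta$ is Fredholm of index zero, it suffices to check (D1)--(D3) for this restriction, with $\Gamma^*$ replaced by the frequencies of such functions.

The zero set of $L$ in $\RE\lambda\ge0$ is compact, and $L\to1$ at infinity. Hence for small patterns $L+P$ is invertible, except possibly near a compact set of points, modulo trivial shifts, at which some multiplier vanishes. Near such a point we eliminate all modes but these {\bf critical} ones. This leaves a holomorphic matrix
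\begin{equation}\label{eq:schur}
h(\lambda,\sigma)=(L+P)_{\rm crit}+O(\|P\|^2),
\end{equation}
the Schur complement. The nullspaces of $L+P$ and $h$ correspond under projection onto the critical modes, and $\|\Delta^{-1}\|\le C(1+\|h^{-1}\|)$.

\subsection{The Hopf bifurcation}
Let $S$ be odd with $S(V)=V-\frac13V^3+O(V^5)$. After rescaling, this includes the activation function used in \cite{GJKV}. Assume that the zeros of $L$ in $\RE\lambda\ge0$ are precisely the points with $\lambda=\pm i\omega_0$ and $|k|=\kappa_0$, where $\omega_0>0$ and $\kappa_0\ge0$. Put $k_0:=(\kappa_0,0,\dots,0)$. Assume also that $b:=\partial_\lambda L(i\omega_0,k_0)$ has positive real part, and that the critical root is
\[
\lambda_*(|k|)=i\omega_0-ic(|k|-\kappa_0)-\beta(|k|-\kappa_0)^2+\cdots,\qquad\RE\beta>0.
\]
Necessarily $c$ is real, and $c=0$ if $\kappa_0=0$. For $\sigma=(\sigma_1,\sigma_\perp)\in\RR^n$ define
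\[
d(\sigma):=\begin{cases}b\beta|\sigma|^2&\text{if }\kappa_0=0,\\[2pt]
b\beta\sigma_1^2+\dfrac{ibc}{2\kappa_0}|\sigma_\perp|^2&\text{if }\kappa_0>0.\end{cases}
\]

\begin{theorem}\label{thm:hopf}
For small $\mu>0$ there is a pattern
\[
V_0=2\sqrt\mu\,\cos(\omega t+\kappa_0x_1)+O(\mu^{3/2}),\qquad\omega=\omega_0+O(\mu^2).
\]
If $\RE d$ is positive definite, then $V_0$ is diffusively stable, so Theorem \ref{thm:main} and Corollary \ref{cor:NF} apply. If $\RE d$ takes a negative value, then $V_0$ is unstable in the sense of Theorem \ref{thm:unstable}.
\end{theorem}
\begin{proof}
We seek $V_0$ as a $2\pi$-periodic function of $\theta=\omega t+\kappa_0x_1$ with first Fourier coefficient $\sqrt r$. The modes other than $e^{\pm i\theta}$ are non-critical. Solving for them by the implicit function theorem leaves
\[
1=(1+\mu)\bigl(1-L(i\omega,k_0)\bigr)\bigl(1-r+O(r^2)\bigr).
\]
Since $\RE b\ne0$, this determines $\mu=r+O(r^2)$ and $\omega=\omega_0+O(r^2)$. Consequently
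\[
P=r(1+2\cos2\theta)+O(r^2).
\]

After a trivial shift, critical modes occur only for $\lambda=0$. The mode $e^{\pm i\theta}$ is then critical if $|k_0\pm\sigma|=\kappa_0$. Near such a point its multiplier is $L_\pm+O(r^2)$, where $L_\pm:=L(\lambda\pm i\omega_0,\sigma\pm k_0)$. We have $L_\pm=b_\pm(\lambda-\lambda_\pm)$, with $b_+$ close to $b$, $b_-$ close to $\bar b$, and
\[
\lambda_+:=\lambda_*(|k_0+\sigma|)-i\omega_0,\qquad\lambda_-:=\overline{\lambda_*(|k_0-\sigma|)}+i\omega_0.
\]
The corresponding diagonal entry of $h$ is $h_\pm=L_\pm+r+O(r^2)$. Since $\RE\lambda_\pm\le0$ and $\RE(1/b)>0$, for $\RE\lambda\ge0$ we obtain
\begin{equation}\label{eq:diagonal}
|h_\pm|\ge C^{-1}\bigl(r+|\lambda-\lambda_\pm|\bigr).
\end{equation}
This settles the points with a single critical mode.

Both modes are critical only at $\sigma=0$. Near $(\lambda,\sigma)=(0,0)$,
\[
h=\begin{bmatrix}L_++r&r\\r&L_-+r\end{bmatrix}+r^2R(\lambda,\sigma),
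\]
with $R$ holomorphic and bounded uniformly in $r$. With $\lambda':=\lambda+ic\sigma_1$ we have
\begin{equation}\label{eq:lambdapm}
\lambda-\lambda_+=\lambda'+d/b+O(|\sigma|^3),\qquad\lambda-\lambda_-=\lambda'+\overline{d/b}+O(|\sigma|^3).
\end{equation}
Translation invariance gives $\det h(0,0)=0$. As $h(0,0)\ne0$, condition (D2) follows. Furthermore,
\[
\det h=L_+L_-+r(L_++L_-)+r^2(R_{22}L_++R_{11}L_-)+r^3R_0,
\]
where $R_0$ is holomorphic, bounded and zero at the origin. Since $\det h(\bar\lambda,-\sigma)=\overline{\det h(\lambda,\sigma)}$, the linear part of $\det h$ has the form $(2r\RE b+O(r^2))\Lambda$, where
\[
\Lambda:=\lambda+ic_r\cdot\sigma,\qquad c_r=(c,0,\dots,0)+O(r^2)\in\RR^n.
\]
In the variables $(\Lambda,\sigma)$ the determinant has no term linear in $\sigma$. Put $y:=|\Lambda|+|\sigma|^2$. Then \eqref{eq:lambdapm} gives, as $(r,\Lambda,\sigma)\to0$,
\begin{equation}\label{eq:det}
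\det h=(b\Lambda+d)(\bar b\Lambda+\bar d)+2r(\Lambda\RE b+\RE d)+o\bigl(y(y+r)\bigr).
\end{equation}
For fixed small $r$, the root through the origin is therefore
\[
\Lambda=-\frac{\RE d(\sigma)}{\RE b}+o(1)|\sigma|^2+O_r(|\sigma|^3),
\]
where $o(1)\to0$ as $r\to0$. This proves the instability statement.

Now let $\RE d$ be positive definite and $\RE\lambda\ge0$. Note that $\RE(d/b)\ge0$. Taking the sum and the difference of the two relations in \eqref{eq:lambdapm}, we find $|\lambda-\lambda_+|+|\lambda-\lambda_-|\ge C^{-1}|\sigma|^2$. By \eqref{eq:diagonal}, $|h_+h_-|\ge C^{-1}r|\sigma|^2$, whereas the product of the off-diagonal entries is at most $2r^2$. So $h$ is invertible if $|\sigma|^2\ge Kr$, with $K$ a large constant.

For $|\sigma|^2\le Kr$ the leading part of \eqref{eq:det} is $|b|^2(\Lambda^2+a_1\Lambda+a_0)$. Here $a_1$ and $a_0$ are real and comparable to $r$ and $r|\sigma|^2$, respectively. For one root of this polynomial both $-\RE\Lambda$ and $|\Lambda|$ are comparable to $r$, and for the other they are comparable to $|\sigma|^2$. Hence $|\det h|\ge C^{-1}y(y+r)$ for $\RE\Lambda\ge0$. This gives (D1), and (D3) with velocity $c_r$.
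\end{proof}

\begin{remark}
For $\kappa_0=0$ the pattern is a spatially uniform oscillation, and for \eqref{NF} the criterion reads
\[
\RE\frac{\int|x|^2J(x)e^{-i\omega_0\tau(x)}\,dx}{\int J(x)e^{-i\omega_0\tau(x)}\,dx}>0.
\]
All hypotheses hold for an inhibitory exponential kernel of critical strength with $\tau=\tau_0+|x|/v$, if $\tau_0>0$ and $v$ is large. Indeed, for $v=\infty$ the first instability is the classical one of $\dot V=-\alpha V-gV(t-\tau_0)$, with $b=\tau_0+(i\omega_0+\alpha)^{-1}$ and $b\beta>0$. The hypotheses persist under perturbation. For $\kappa_0>0$ the criterion is $\RE(b\beta)>0$, together with $c\,\IM b<0$ if $n\ge2$. These are conditions of Benjamin--Feir type, as suggested by formal amplitude equations, cf.\ \cite{VCM,Hoyle}. \hfill$\lozenge$
\end{remark}

\subsection{The Turing bifurcation}
Let $n=2$. Assume that the zeros of $L$ in $\RE\lambda\ge0$ are precisely the points with $\lambda=0$ and $|k|=\kappa_0>0$. Assume that $b:=\partial_\lambda L$ and the second radial derivative of $L$ are positive there. Then $L(0,k)\ge0$ near this circle. These assumptions hold for a Mexican hat kernel whose Fourier transform has a single, non-degenerate maximal circle, if the delays are a small multiple of a fixed function. They also hold for the Swift--Hohenberg equation.

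We let $S$ depend smoothly on a parameter $\eps$, with
\[
S(V)=V+\eps V^2-V^3+O\bigl(|\eps||V|^3+V^4\bigr).
\]
After rescaling, this describes a logistic function whose threshold is close to the resting potential. Let $k_1,\dots,k_6$ be the consecutive vertices of a regular hexagon on the circle $|k|=\kappa_0$. They generate a lattice $\Gamma_0^*$.

\begin{theorem}\label{thm:hex}
Fix $\mu_0\in(-\frac1{15},\frac{16}3)$ and let $a$ be the larger root of $15a^2-2a=\mu_0$. For small $\eps\ne0$ and $\mu=\mu_0\eps^2$ there is a steady hexagonal pattern
\[
V_0=\eps v_0+O(\eps^2),\qquad v_0:=a\sum_{j=1}^6e^{ik_j\cdot x}.
\]
It is diffusively stable with $c=0$. In particular, it is stable in the whole plane against all sufficiently small bounded perturbations.
\end{theorem}

The existence of these hexagons and their range of stability in the amplitude equations are classical \cite{EC,Hoyle}, see also \cite{DSSS03} for the Swift--Hohenberg equation. We include the proof because we need the estimate (D3) in the presence of delays.

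\begin{proof}
Note that $\frac1{15}<a<\frac23$. With $V=\eps v$ the stationary equation reads
\[
Lv=\eps^2\,\hat\pi\,\bigl(\mu_0v+v^2-v^3+O(\eps)\bigr).
\]
Among the functions with frequencies in $\Gamma_0^*$ and the full symmetry of the hexagon, the nullspace of $L$ is spanned by $v_0$. Lyapunov--Schmidt reduction gives $\mu_0a+2a^2-15a^3=O(\eps)$. Our $a$ is a simple root of the left-hand side, which proves existence. Moreover,
\[
P=\eps^2\bigl(3v_0^2-2v_0-\mu_0+O(\eps)\bigr).
\]

Two distinct points of $\Gamma_0^*$ that are at most $2\kappa_0$ apart have distance $\kappa_0$, $\sqrt3\kappa_0$ or $2\kappa_0$. In each case the circles of radius $\kappa_0$ about them meet only in lattice points. Thus for $\sigma\notin\Gamma_0^*$ there is at most one critical mode. Near such a point, with $k$ the wave vector of that mode,
\[
h=L(0,k)+\lambda(b+o(1))+\eps^2(3a^2+2a)+O(\eps^3).
\]
This does not vanish for $\RE\lambda\ge0$.

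Near $(\lambda,\sigma)=(0,0)$ the critical modes are $k_1,\dots,k_6$. The operator $L+P$ is self-adjoint for $\lambda=0$. So
\[
h(\lambda,\sigma)=h(0,\sigma)+\lambda(b+o(1)),\qquad h(0,\sigma)=\diag L(0,k_j+\sigma)+\eps^2B(\sigma),
\]
where $B(\sigma)$ is Hermitian, with derivatives bounded uniformly in $\eps$. Up to $O(\eps)$, the matrix $B(0)$ is circulant. Its entries are $3a^2+2a$, $6a^2-2a$, $6a^2$ and $3a^2$ for pairs of wave vectors at angles $0^\circ$, $60^\circ$, $120^\circ$ and $180^\circ$. The eigenvalues of this circulant matrix are
\[
30a^2-2a,\qquad6a,\qquad4a-6a^2\ \text{(twice)},\qquad0\ \text{(twice)},
\]
and the first three are positive. By translation invariance and hexagonal symmetry, $B(0)$ vanishes exactly on the two-dimensional space
\[
\mathcal N:=\{(k_j\cdot e)_{j=1}^6:e\in\CC^2\}.
\]
Hence $B(0)$ is uniformly positive definite on $\mathcal N^\perp$, and (D2) holds.

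The symmetry $x\mapsto-x$ conjugates $B(\sigma)$ to $B(-\sigma)$ and acts as $-1$ on $\mathcal N$. The part of $B$ that is linear in $\sigma$ therefore vanishes as a form on $\mathcal N$. Let $u$ be a unit vector, with component $u_\perp$ in $\mathcal N^\perp$. Then
\[
\br{B(\sigma)u,u}\ge C^{-1}|u_\perp|^2-C|\sigma||u_\perp|-C|\sigma|^2\ge(2C)^{-1}|u_\perp|^2-C'|\sigma|^2.
\]
The entries $L(0,k_j+\sigma)$ are non-negative, and they equal a fixed positive multiple of $(k_j\cdot\sigma)^2$ up to $O(|\sigma|^3)$. A non-zero vector in $\CC^2$ annihilates at most one of $k_1,k_2,k_3$. Therefore $\sum_j(k_j\cdot\sigma)^2|u_j|^2$ is positive for $u\in\mathcal N$ and $\sigma\ne0$. By compactness there is $c_0>0$ such that the diagonal part of $h(0,\sigma)$ contributes at least $c_0|\sigma|^2$ whenever $|u_\perp|\le c_0$. Treating this case and the case $|u_\perp|>c_0$ separately, we find
\[
h(0,\sigma)\ge C^{-1}\min\{|\sigma|^2,\eps^2\}
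\]
for small $\sigma$ and $\eps$. Since $b>0$, it follows for $\RE\lambda\ge0$ that
\[
|\br{h(\lambda,\sigma)u,u}|\ge C^{-1}\bigl(|\lambda|+\min\{|\sigma|^2,\eps^2\}\bigr).
\]
This gives (D1) and (D3).
\end{proof}

\section{Discussion}\label{sec:discussion}
We have shown that a spectral computation on a single period cell decides the stability of a pattern on all of $\RR^n$, apart from the marginal cases and those with several group velocities. The state space carries the supremum norm, as in \cite{GJKV}. The constants in Theorem \ref{thm:main} apply in particular on every torus that fits a whole number of cells. There, the size of the admissible perturbations does not shrink as the torus grows, although the spectral gap closes.

At a Hopf point on a bounded domain, the first Lyapunov coefficient determines stability. Theorem \ref{thm:hopf} identifies the additional quantity that is needed on $\RR^n$, namely the quadratic form $\RE d$. Theorem \ref{thm:hex} shows that hexagonal planforms of the type found in \cite{EC} are stable without any restriction on the symmetry of the perturbation. By Remark \ref{rem:pde} the same conclusion holds for hexagons in the Swift--Hohenberg equation.

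The main restriction is the common group velocity in (D3). It is no restriction for plane waves and uniform oscillations, and for hexagons it follows from symmetry. In general it excludes standing waves, whose neutral modes propagate in different directions. Their stability against bounded perturbations is not settled here. Nor have we tracked how $\eps_0$ depends on the distance to the bifurcation point.

\end{document}
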